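\documentclass[11pt, letterpaper]{article}
\usepackage{geometry}
\usepackage{amssymb, amsmath, amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Dimension-free Bernstein--Markov and heat smoothing estimates in Gauss space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the exponents $p$ for which two conjectured dimension-free inequalities hold in Gauss space: the Bernstein--Markov inequality for polynomials, proposed by Eskenazis and Ivanisvili, and the heat smoothing inequality of Mendel and Naor for functions of large Hermite rank. Both hold for every $2\le p<\infty$, with explicit constants. Both fail, by a power of the degree, for every $1\le p<2$. The counterexamples are multilinear, so they also disprove the Mendel--Naor conjecture on the discrete cube, already for real-valued functions. The positive results combine the representation of a function as an iterated divergence with integration by parts on the complexified space. Applications to the shift operator on Hermite expansions and to polynomial approximation are given.
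\end{abstract}

%============================================
\section{Introduction}
%============================================

Let $X$ be a standard Gaussian vector in $\R^n$, with law $\gamma$, and write $\|\cdot\|_p$ for the norm of $L^p(\gamma)$. Denote by $D$ the gradient, by $L=\Delta-x\cdot D$ the Ornstein--Uhlenbeck operator and by $P_t=e^{tL}$ its semigroup. A function $f$ has {\it Hermite rank at least} $d$ if it is orthogonal to all polynomials of degree less than $d$. The Hermite expansion shows that $\|Df\|_2\le \sqrt d\,\|f\|_2$ for polynomials of degree at most $d$, and that $\|P_tf\|_2\le e^{-dt}\|f\|_2$ for functions of Hermite rank at least $d$. On the real line, the first inequality has a classical extension to $L^p$ (see \cite{freud, ei1}).

\begin{thm}[Freud's inequality]\label{freud}
Let $n=1$ and $1\le p<\infty$. Every polynomial $f$ of degree at most $d$ satisfies $\|f'\|_p\le C\sqrt{d/p}\,\|f\|_p$, where $C$ is an absolute constant.
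\end{thm}

We are interested in $L^p$ versions of the two inequalities with constants that do not depend on $n$. Eskenazis and Ivanisvili \cite{ei1} asked whether
\begin{equation}\label{BM}
\|Df\|_p\le C_p\sqrt d\,\|f\|_p \qquad \mbox{for $f$ of degree at most $d$.}
\end{equation}
The second inequality is the subject of the {\it heat smoothing conjecture}, which originates in the work of Mendel and Naor \cite{mn} on super-expanders (see also \cite{hmo, ei2}). It asserts that, for $1<p<\infty$,
\begin{equation}\label{HS}
\|P_tf\|_p\le C_pe^{-c_pdt}\|f\|_p \qquad \mbox{for $f$ of rank at least $d$ and $t\ge0$.}
\end{equation}
The conjecture was formulated on the cube $\{-1,1\}^n$, where the Walsh functions replace the Hermite polynomials, and for functions with values in a $K$-convex Banach space. Its Gaussian form is studied in \cite{ei3}. Integrating in $t$, one sees that (\ref{HS}) implies $\|Lf\|_p\ge c'_p\,d\,\|f\|_p$.

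Heilman, Mossel and Oleszkiewicz \cite{hmo} proved (\ref{HS}) for $d=1$, and for functions on the cube with values in $\{-1,0,1\}$. The Gaussian conjecture was verified for analytic polynomials on $\C^n$ in \cite{ei3}. For general real functions, complex hypercontractivity gives the following estimates (see \cite{ei1, ei2, in}).

\begin{prop}\label{known}
Let $1<p<\infty$ and $\vartheta_p=\frac2\pi\arcsin|1-\frac2p|$. Then $\|Df\|_p\le C_p d^{(1+\vartheta_p)/2}\|f\|_p$ if $f$ has degree at most $d$, and $\|Lf\|_p\ge c_pd^{1-\vartheta_p}\|f\|_p$ if $f$ has rank at least $d$.
\end{prop}

Recently Kosov \cite{kosov} proved (\ref{BM}) for even integers $p$, and obtained the exponent $\frac12+\frac2{3p}$ for all $p\ge4$. To our knowledge, (\ref{BM}) was open for every other $p>1$, and (\ref{HS}) for every $p\ne2$. This leads to the problem that we solve here.

\medskip
\noindent
{\bf Question:} For which $p$ do (\ref{BM}) and (\ref{HS}) hold in Gauss space?

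\medskip
In both cases the answer is: exactly for $p\ge2$. More precisely, we prove the following results.
\begin{itemize}
\item[(i)] If $p\ge2$ and $f$ has degree at most $d$, then (Theorem \ref{main1})
\[
\|Df\|_p\le e\sqrt{2d/p}\,\|f\|_p .
\]
Thus Freud's inequality holds in every dimension, with the same dependence on $d$ and $p$.
\item[(ii)] If $p\ge2$ and $f$ has Hermite rank at least $d$, then (Theorem \ref{main2})
\[
\|P_tf\|_p\le e^{-2dt/p}\|f\|_p .
\]
\item[(iii)] If $1\le p<2$, there are polynomials $f$ of degree at most $d$ and $g$ of rank at least $d$ with (Theorem \ref{main3})
\[
\|Df\|_p\ge c_pd^{(1+\eta)/2}\|f\|_p,\qquad \|Lg\|_p\le C_pd^{1-\eta}\|g\|_p,
\]
where $\eta=c(2-p)$ and $c>0$ is absolute. The second statement also holds on the cube, so the conjecture of Mendel and Naor is false.
\end{itemize}
For $1<p<2$ we have $\vartheta_p\le 2-p$. Hence the loss in the exponents of Proposition \ref{known} is necessary in this range, up to an absolute factor. We do not find the exact exponents for $p<2$, and we do not decide (\ref{HS}) on the cube for $p>2$.

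The proof of (ii) uses a device of Nualart and Zhou \cite{nz}, introduced to bound total variation distances in the Breuer--Major theorem. They write a function of Hermite rank $d$ as the $d$-fold divergence of a shift of its Hermite expansion, and they estimate expectations by applying the duality between divergence and derivative repeatedly. For both (i) and (ii) we work on $\C^n$, equipped with a family of Gaussian measures $\mu_\sigma$ that starts from $\mu_0=\gamma$. The derivative in $\sigma$ of an expectation is the expectation of a divergence. Applying duality twice, we show that the norm of a polynomial in $L^p(\mu_\sigma)$ is log-convex in $\sigma$ when $p\ge2$, and this gives (i). For (ii) we prove that the dual norm of an iterated divergence is log-convex too. The divergence representation then identifies its rate of decay.

Several other ideas are borrowed. The measures $\mu_\sigma$ are those of the two-parameter Segal--Bargmann transform (see \cite{dh}). The proof of (ii) is modelled on Berndtsson's curvature computation \cite{ber}, on the use of weights $|F|^{q-2}$ in \cite{bp}, and on the passage from convexity to monotonicity in \cite{bl}. A direct use of that method leaves an error proportional to $n$. We cancel it with a complex analogue of the second order Poincar\'e inequality of \cite{cfm}. The building block for (iii) is a random energy model at complex temperature (see \cite{kk}), and its iteration uses an error reduction in the spirit of \cite{sher}.

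Section 2 fixes the notation and recalls the tools we need. Section 3 establishes three estimates for the measures $\mu_\sigma$. The main theorems are stated and proved in Section 4, first for $p\ge2$ and then for $p<2$. Section 5 gives applications, and three technical lemmas are proved in the Appendix.

%============================================
\section{Preliminaries}
%============================================

Functions on $\R^n$ are real-valued unless stated otherwise, and $Z$ is a $N(0,1)$ random variable. A polynomial on $\R^n$ is identified with its holomorphic extension to $\C^n$.

\subsection{Malliavin calculus and the shift operator}

For a smooth vector field $u$ put $\delta(u)=\sum_j(x_ju_j-\partial_ju_j)$, so that $L=-\delta D$. Let $\delta^d$ be the iterated divergence. If $u$ is a smooth, compactly supported function with values in $(\R^n)^{\otimes d}$ and $g$ is smooth, we have the duality relationship (see \cite{nualart})
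\begin{equation}\label{dua}
\EE\big(g\,\delta^d(u)\big)=\EE\langle D^dg,u\rangle .
\end{equation}
The shift operator is $T_1=-DL^{-1}$. For $n=1$ it maps the Hermite polynomial $H_m$ to $H_{m-1}$. Let $T_d$ be its $d$th iterate, acting componentwise. Each application of $T_1$ lowers the rank by at most one, and $f=\delta(T_1f)$ for centered $f$. Therefore, as in \cite{nz}, a polynomial of rank at least $d$ satisfies
\begin{equation}\label{rep}
f=\delta^d(T_df).
\end{equation}

\begin{lemma}\label{dense}
Let $1<p<\infty$ and $d\ge1$. Every $f\in L^p(\gamma)$ of rank at least $d$ is a limit in $L^p(\gamma)$ of functions $\delta^d(u)$, with $u$ smooth and compactly supported.
\end{lemma}

\begin{proof}
Polynomials are dense in $L^p(\gamma)$, and the orthogonal projection on the finite-dimensional space of polynomials of degree less than $d$ is continuous on $L^p(\gamma)$. So we may assume that $f$ is a polynomial. Let $\chi$ be smooth, compactly supported and equal to one near the origin. By (\ref{rep}) and dominated convergence, $\delta^d(\chi(\cdot/k)T_df)\to f$ as $k\to\infty$.
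\end{proof}

Let $Y$ be an independent copy of $X$. For a polynomial $f$ set
\begin{equation}\label{rot}
f_\tau=f(X\cos\tau+Y\sin\tau).
\end{equation}
For real $\tau$, the derivative of $f_\tau$ in $\tau$ has $L^p$ norm $\|Z\|_p\|Df\|_p$. If $\cos\tau=e^{-t}$ and $0\le\tau<\pi/2$, then $\tau\le\sqrt{2t}$ and $P_tf(X)=\EE(f_\tau|X)$. This is the rotation argument of Maurey and Pisier \cite{pisier}, and it gives, for $p\ge1$,
\begin{equation}\label{MP}
\|f-P_tf\|_p\le\sqrt{2t}\,\|Z\|_p\|Df\|_p .
\end{equation}
We also recall that $\sqrt{p/e}\le\|Z\|_p\le\sqrt p$ for $p\ge1$.

\subsection{Complex Gaussian vectors}

Let $W$ be a standard complex Gaussian vector in $\C^n$, independent of $X$, with $\EE|W_j|^2=1$. For $\sigma\ge0$ let $\mu_\sigma$ be the law of
\[
Z_\sigma=X+\sqrt{e^\sigma-1}\,W,
\]
and let $\|\cdot\|_{p,\sigma}$ be the norm of $L^p(\mu_\sigma)$. For $\sigma>0$, the density of $\mu_\sigma$ at $z=x+iy$ is $e^{-\varphi_\sigma(z)}$, where
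\[
\varphi_\sigma(z)=\frac{|x|^2}{e^\sigma+1}+\frac{|y|^2}{e^\sigma-1}+\frac n2\log\big(\pi^2(e^{2\sigma}-1)\big).
\]
On $\C^n$ we write $\partial_j=\partial/\partial z_j$ and $\db_j=\partial/\partial\bar z_j$. A dot denotes a derivative in $\sigma$. With $c_\sigma=e^\sigma/(e^{2\sigma}-1)$, direct differentiation gives
\begin{equation}\label{phi}
\partial_j\db_k\varphi_\sigma=c_\sigma\mathbf 1_{\{j=k\}},\qquad
\db_j\dot\varphi_\sigma=\dot c_\sigma z_j+2c_\sigma^2\bar z_j,\qquad
\ddot\varphi_\sigma+2nc_\sigma^2=\frac1{c_\sigma}\sum_j|\db_j\dot\varphi_\sigma|^2 .
\end{equation}

The divergence extends to $\C^n$ by $\delta(u)=\sum_j(z_ju_j-\partial_ju_j)$. Set
\[
\LL h=\delta(\partial h)=\sum_j(z_j\partial_jh-\partial_j^2h),\qquad \bar\LL h=\sum_j(\bar z_j\db_jh-\db_j^2h).
\]
On polynomials in $z$ we have $\LL=-L$.

\begin{lemma}\label{flow}
If $h$ is smooth on $\C^n$ and all its derivatives have polynomial growth, then
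\[
\frac d{d\sigma}\EE h(Z_\sigma)=e^\sigma\sum_j\EE\,\partial_j\db_jh(Z_\sigma)=\EE\,\LL h(Z_\sigma)=\EE\,\bar\LL h(Z_\sigma).
\]
\end{lemma}

\begin{proof}
The first equality is the heat equation. Each coordinate $\zeta$ of $Z_\sigma$ satisfies $\EE\zeta^2=1$ and $\EE|\zeta|^2=e^\sigma$. Gaussian integration by parts therefore yields the duality formula $\EE\,\delta(u)(Z_\sigma)=e^\sigma\sum_j\EE\,\db_ju_j(Z_\sigma)$. Take $u=\partial h$ to get the second equality. The third follows by conjugation.
\end{proof}

If $F$ is holomorphic and $\phi=\phi(w)$ is a smooth function on $\C$, then
\begin{equation}\label{chain}
\LL(\phi\circ F)=\phi_w(F)\LL F-\phi_{ww}(F)\Gamma,\qquad \sum_j\partial_j\db_j(\phi\circ F)=\phi_{w\bar w}(F)|\partial F|^2,
\end{equation}
where $\Gamma=\sum_j(\partial_jF)^2$. Note that $|\Gamma|\le|\partial F|^2$.

\subsection{H\"ormander's inequality}

Let $\Omega\subset\C^n$ be an open ball and let $\psi$ be smooth and real on $\overline\Omega$, with complex Hessian at least $cI$, $c>0$. In this subsection norms and adjoints refer to $L^2(\Omega,e^{-\psi})$. We denote by $\Pi$ the orthogonal projection onto the holomorphic functions. The next result is in \cite[Chapter II]{hor}; see also \cite[Section 4.3]{cs}.

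\begin{prop}\label{horm}
Every $(0,1)$-form $\beta=\sum_j\beta_jd\bar z_j$ in the domains of $\db$ and $\db^*$ satisfies
\begin{equation}\label{mkh}
c\|\beta\|^2+\sum_{j,k}\|\db_k\beta_j\|^2\le\|\db\beta\|^2+\|\db^*\beta\|^2 .
\end{equation}
For every function $h$ in the domain of $\db$, one has $h-\Pi h=\db^*\beta$ for some such form with $\db\beta=0$, and
\begin{equation}\label{hor1}
c\|h-\Pi h\|^2\le\|\db h\|^2 .
\end{equation}
\end{prop}

\subsection{Multilinear polynomials}

Let $Q=\sum_S\widehat Q(S)x^S$ be multilinear, where $x^S=\prod_{i\in S}x_i$. We say that $Q$ has {\it degrees in} $I$ if $\widehat Q(S)=0$ whenever $|S|\notin I$. For $\theta>0$ put
\[
[Q]_\theta=\sum_S|\widehat Q(S)|\,\theta^{|S|}.
\]
This norm is multiplicative on polynomials in disjoint sets of variables. Both in Gauss space and on the cube with the uniform measure, $Lx^S=-|S|x^S$ and $P_t=e^{tL}$ is a contraction of every $L^p$.

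We need two inequalities for independent centered complex random variables $Y_i$. They follow from those of von Bahr and Esseen \cite{vbe} and of Rosenthal \cite{ros}. With an absolute constant $C_0\ge1$,
\begin{align}
\Big\|\sum Y_i\Big\|_q&\le C_0\Big(\sum\|Y_i\|_q^q\Big)^{1/q}, &&1\le q\le2,\label{vbe}\\
\Big\|\sum Y_i\Big\|_r&\le C_0\Big\|\sum Y_i\Big\|_2+C_0\Big(\sum\|Y_i\|_r^r\Big)^{1/r}, &&2\le r\le3.\label{ros}
\end{align}

%============================================
\section{Basic estimates on the complexified space}
%============================================

Throughout this section $2\le p<\infty$ and $q=p/(p-1)$. The first estimate controls the growth of a polynomial away from the real space.

\begin{prop}\label{growth}
For every nonzero polynomial $F$, the function $\sigma\mapsto\log\|F\|_{p,\sigma}$ is convex. If $F$ has degree at most $d$, then
\begin{equation}\label{gr}
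\|F\|_{p,\sigma}\le e^{d\sigma/2}\|F\|_p,\qquad\sigma\ge0 .
\end{equation}
\end{prop}

\begin{proof}
By continuity in $p$ we may assume $p>2$. Put $\phi(w)=(|w|^2+\eps)^{p/2}$ with $0<\eps\le1$, and $h_\eps=\phi\circ F$. Two applications of Lemma \ref{flow} give
\[
\frac d{d\sigma}\EE h_\eps(Z_\sigma)=\EE\,\LL h_\eps(Z_\sigma),\qquad
\frac{d^2}{d\sigma^2}\EE h_\eps(Z_\sigma)=\EE\,\LL\bar\LL h_\eps(Z_\sigma).
\]
By (\ref{chain}),
\[
\LL\bar\LL h_\eps=\phi_{w\bar w}(F)|\LL F|^2-2\re\big(\phi_{ww\bar w}(F)\,\Gamma\,\overline{\LL F}\big)+\phi_{ww\bar w\bar w}(F)|\Gamma|^2 .
\]
The derivatives of $\phi$ of order $k\le4$ are bounded by $C(1+|w|^{p-k})$, uniformly in $\eps$. Hence $h_\eps$, $\LL h_\eps$ and $\LL\bar\LL h_\eps$ are dominated by
\[
C(1+|z|^2)^m\big(1+|F|^{p-4}|\partial F|^2\big)
\]
for some $m$. Because $p>2$, Lemma \ref{integ} with $b=p-2$ shows that this function is $\mu_\sigma$-integrable for every $\sigma>0$. Moreover $\mu_\sigma\le C\mu_{\sigma_1}$ for $0<\sigma_0\le\sigma\le\sigma_1$. Thus the three expectations converge as $\eps\to0$, locally uniformly in $\sigma>0$.

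Near a point where $F\ne0$ we can write $|F|^p=G\bar G$, with $G$ a holomorphic branch of $F^{p/2}$. The quotient $\Lambda=\LL G/G$ does not depend on the branch, and
\[
\LL|F|^p=\Lambda|F|^p,\qquad \LL\bar\LL|F|^p=|\LL G|^2=|\Lambda|^2|F|^p .
\]
So the function $\Psi(\sigma)=\int|F|^pd\mu_\sigma$ satisfies
\[
\Psi'=\int\Lambda|F|^pd\mu_\sigma,\qquad\Psi''=\int|\Lambda|^2|F|^pd\mu_\sigma .
\]
The Cauchy--Schwarz inequality gives $(\Psi')^2\le\Psi\Psi''$, and $\Psi$ is continuous at $0$. This proves the convexity.

Finally, $\Psi(\sigma)\le C_Fe^{pd\sigma/2}$ for all $\sigma\ge 0$. A convex function that is bounded above on $[0,\infty)$ is nonincreasing. Applying this to $\log\Psi(\sigma)-pd\sigma/2$ gives (\ref{gr}).
\end{proof}

The second estimate is a dual counterpart of (\ref{gr}).

\begin{prop}\label{decay}
Let $f\in L^p(\gamma)$ have Hermite rank at least $d\ge1$. For every polynomial $g$ and every $\sigma>0$,
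\[
|\EE(fg)|\le e^{-d\sigma/2}\|f\|_p\|g\|_{q,\sigma}.
\]
\end{prop}

\begin{proof}
By Lemma \ref{dense} we may assume that $f=\delta^d(u)\ne0$, with $u$ smooth and supported in $\{|x|\le R_0\}$. Let $B_R$ be the open ball of radius $R$ in $\C^n$. For $R>R_0$ and $F$ holomorphic in $B_R$, define $\ell(F)=\int fF\,d\gamma$, and put
\[
m_R(\sigma)=\inf\Big\{\int_{B_R}|F|^qd\mu_\sigma:\ F\mbox{ holomorphic in }B_R,\ \ell(F)=1\Big\}.
\]
The infimum is attained, by Montel's theorem and Fatou's lemma, so it is positive. It is continuous in $\sigma>0$, because $\varphi_\sigma$ depends continuously on $\sigma$, uniformly on $B_R$. It increases with $R$ to a limit $m(\sigma)$. For each polynomial $g$,
\begin{equation}\label{mg}
m(\sigma)\,|\ell(g)|^q\le\|g\|_{q,\sigma}^q .
\end{equation}
In particular $m$ is finite. We bound $m$ from below in three steps.

\medskip
\noindent{\it Step 1: $\log m$ is concave.} Fix $\sigma>0$ and $R>2R_0$, and let $F$ be a minimizer for $m_R(\sigma)$. Then $\int_{B_{R/2}}|F|^qd\mu_\sigma\ge m_{R/2}(\sigma)$. Let $G$ be the holomorphic function given by Lemma \ref{direction}, and put $w=G/F$. That lemma gives
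\begin{equation}\label{curv}
\int_{B_R}\big(|w-\dot\varphi_\sigma|^2-\ddot\varphi_\sigma\big)|F|^qd\mu_\sigma\le e_R(\sigma)\,m_R(\sigma),
\end{equation}
where
\[
e_R(\sigma)=2nc_\sigma^2\Big(1-\frac{m_{R/2}(\sigma)}{m_R(\sigma)}\Big)+\frac{32c_\sigma}{R^2}.
\]
In particular $w\in L^2(B_R,|F|^q\mu_\sigma)$. With $a=q/2\le1$ and small $\lambda\in\C$, set
\[
\Phi(\lambda)=\int_{B_R}\Big|F+\frac\lambda aG\Big|^qd\mu_{\sigma+2\re\lambda}.
\]
We have, for all $\zeta\in\C$,
\[
|1+\zeta/a|^q=1+2\re\zeta+|\zeta|^2+\tfrac{a-1}a\re\zeta^2+O\big(\min(|\zeta|^2,|\zeta|^3)\big),
\]
and, uniformly on $B_R$,
\[
e^{\varphi_\sigma-\varphi_{\sigma+2\re\lambda}}=1-2\dot\varphi_\sigma\re\lambda+2(\dot\varphi_\sigma^2-\ddot\varphi_\sigma)(\re\lambda)^2+O(|\lambda|^3).
\]
Take $\zeta=\lambda w$ and let $\mathcal M_\rho$ denote the average over the circle $|\lambda|=\rho$. By dominated convergence,
\[
\mathcal M_\rho\Phi=m_R(\sigma)+\rho^2\int_{B_R}\big(|w-\dot\varphi_\sigma|^2-\ddot\varphi_\sigma\big)|F|^qd\mu_\sigma+o(\rho^2).
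\]
By the definition of $m_R$,
\[
\log m_R(\sigma+2\re\lambda)\le\log\Phi(\lambda)-q\log|1+\lambda\ell(G)/a| .
\]
The last term is harmonic near $0$, so its average vanishes. Jensen's inequality and (\ref{curv}) now yield
\begin{equation}\label{visc}
\limsup_{\rho\to0}\rho^{-2}\big(\mathcal M_\rho\log m_R(\sigma+2\re\lambda)-\log m_R(\sigma)\big)\le e_R(\sigma).
\end{equation}

For a $C^2$ function in place of $\log m_R$, the left-hand side of (\ref{visc}) is the second derivative. Define $E_R$ by $E_R''=e_R$ and $E_R(1)=E_R'(1)=0$. By (\ref{visc}), for $\eps>0$ the function $\log m_R-E_R-\eps\sigma^2$ has no local minimum in $(0,\infty)$, even after adding an affine function. It is therefore concave, and so is $\log m_R-E_R$. As $R\to\infty$, the functions $e_R$ are locally uniformly bounded and tend to zero pointwise. Hence $E_R\to0$, and $\log m$ is concave.

\medskip
\noindent{\it Step 2: $m(\sigma)\ge c\,e^{qd\sigma/2}$ for large $\sigma$.} Here constants may depend on $u$, $n$, $d$ and $q$. Let $R=e^{\sigma/2}\ge2R_0+2$. On $B_R$ the density of $\mu_\sigma$ is at least $cR^{-2n}$. The duality (\ref{dua}) and Cauchy's estimates give
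\[
|\ell(F)|=|\EE\langle D^dF,u\rangle|\le C\sup_{|z|\le R_0}|D^dF|\le CR^{-d}\Big(\int_{B_R}|F|^qd\mu_\sigma\Big)^{1/q}.
\]
Thus $m(\sigma)\ge m_R(\sigma)\ge cR^{qd}$.

\medskip
\noindent{\it Step 3: Conclusion.} Let $R>2R_0$ and $\ell(F)=1$. The sub-mean value property of $|F|^q$ around each real point $x$ with $|x|\le R_0$, followed by H\"older's inequality, gives
\[
\int_{B_R}|F|^qd\mu_\sigma\ge \pi_R\int_{|x|\le R_0}|F|^qd\gamma\ge\pi_R\|f\|_p^{-q},
\]
where $\pi_R=P(\sqrt{e^\sigma-1}\,|W|<R/2)$. Letting $R\to\infty$, we obtain $m(\sigma)\ge\|f\|_p^{-q}$ for all $\sigma>0$. By Steps 1 and 2, the function $\log m(\sigma)-qd\sigma/2$ is concave and bounded below at infinity, so it is nondecreasing. Comparing with its values near $\sigma=0$, we get $m(\sigma)\ge e^{qd\sigma/2}\|f\|_p^{-q}$. Together with (\ref{mg}), this proves the proposition.
\end{proof}

The third estimate measures the analyticity produced by the semigroup. Its proof is a computation of the kind used for complex hypercontractivity (see \cite{janson}).

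\begin{prop}\label{smooth}
Define $\sigma(t)$ by $e^{\sigma(t)}=1+\frac2p(e^{2t}-1)$. Then $\|P_tg\|_{q,\sigma(t)}\le\|g\|_q$ for every polynomial $g$ and every $t\ge0$.
\end{prop}

\begin{proof}
Let $\phi(w)=(|w|^2+\eps)^{q/2}$ and $k=2/q-1=1-2/p$. Then $|\phi_{ww}|\le k\phi_{w\bar w}$, and $\sigma'=2(1-ke^{-\sigma})$. Write $F=P_tg$, so that $\partial_tF=-\LL F$. All expectations below are taken at $Z_{\sigma(t)}$. By Lemma \ref{flow} and (\ref{chain}),
\[
I:=\EE\,\LL(\phi\circ F)=e^\sigma\,\EE\big(\phi_{w\bar w}(F)|\partial F|^2\big)\ge0
\]
and
\[
\re\EE\big(\phi_w(F)\LL F\big)=I+\re\EE\big(\phi_{ww}(F)\Gamma\big)\ge(1-ke^{-\sigma})I .
\]
Consequently,
\[
\frac d{dt}\EE\phi(F)=\sigma'I-2\re\EE\big(\phi_w(F)\LL F\big)\le0 .
\]
Integrate from $0$ to $t$ and let $\eps\to0$.
\end{proof}

%============================================
\section{Main results}
%============================================

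\subsection{Case $p\ge2$}

\begin{thm}\label{main1}
Let $2\le p<\infty$. For every $n$ and every polynomial $f$ on $\R^n$ of degree at most $d$,
\[
\|Df\|_p\le e\sqrt{\frac{2d}p}\,\|f\|_p,\qquad\|Lf\|_p\le2e\,d\,\|f\|_p .
\]
\end{thm}

\begin{proof}
We may assume $d\ge1$. The map $\tau\mapsto f_\tau$ defined in (\ref{rot}) is entire, with values in complex $L^p$. Let $\tau=\alpha+i\beta$. By rotation invariance, $X\cos\tau+Y\sin\tau$ has the same law as $X\cosh\beta+iY\sinh\beta$. This law is $\mu_\sigma$, with $e^\sigma=\cosh2\beta\le e^{2\beta^2}$. Proposition \ref{growth} gives
\[
\|f_\tau\|_p\le e^{d|\tau|^2}\|f\|_p .
\]
We apply Cauchy's estimates on the circles $|\tau|^2=1/(2d)$ and $|\tau|^2=1/d$. The first two derivatives at $\tau=0$ then satisfy
\[
\|f_0'\|_p\le\sqrt{2ed}\,\|f\|_p,\qquad\|f_0''\|_p\le2ed\,\|f\|_p .
\]
To finish, note that $\|f'_0\|_p=\|Z\|_p\|Df\|_p\ge\sqrt{p/e}\,\|Df\|_p$ and $\EE(f_0''|X)=Lf(X)$.
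\end{proof}

\begin{remark}
The order $\sqrt{d/p}$ is optimal in both parameters. If $Lf=-df$, then (\ref{MP}) with $t=1/d$ gives $\|Df\|_p\ge\frac25\sqrt{d/p}\,\|f\|_p$.
\end{remark}

\begin{thm}\label{main2}
Let $2\le p<\infty$. For every $n$, every $f\in L^p(\gamma)$ of Hermite rank at least $d\ge1$ and every $t\ge0$,
\[
\|P_tf\|_p\le\Big(1+\frac2p(e^{2t}-1)\Big)^{-d/2}\|f\|_p\le e^{-2dt/p}\|f\|_p .
\]
In particular, if $f$ is also a polynomial,
\[
\|Lf\|_p\ge\frac{2d}p\|f\|_p,\qquad\|Df\|_p\ge\frac{\sqrt d}{2p}\|f\|_p .
\]
\end{thm}

\begin{proof}
Let $t>0$ and let $g$ be a polynomial. Propositions \ref{decay} and \ref{smooth} give
\[
|\EE(gP_tf)|=|\EE(fP_tg)|\le e^{-d\sigma(t)/2}\|f\|_p\|P_tg\|_{q,\sigma(t)}\le e^{-d\sigma(t)/2}\|f\|_p\|g\|_q .
\]
Polynomials are dense in $L^q(\gamma)$, so the first inequality follows. The second holds because $1-\frac2p+\frac2pe^{2t}\ge e^{4t/p}$, by convexity of the exponential. For the bound on $Lf$, use $f=-\int_0^\infty P_tLf\,dt$ and note that $Lf$ has rank at least $d$. For the bound on $Df$, take $t=p/(2d)$ in (\ref{MP}).
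\end{proof}

\subsection{Case $1\le p<2$}

\begin{thm}\label{main3}
There is an absolute constant $c>0$ with the following property. Let $1\le p<2$ and $\eta=c(2-p)$. Then there are $c_p,C_p>0$ such that, for every $d\ge1$, the following statements hold in a suitable dimension, both in Gauss space and on the cube.
\begin{itemize}
\item[(i)] Some nonzero multilinear polynomial $f$ of degree at most $d$ satisfies
\[
\|Lf\|_p\ge c_pd^{1+\eta}\|f\|_p .
\]
In Gauss space it also satisfies $\|Df\|_p\ge c_pd^{(1+\eta)/2}\|f\|_p$.
\item[(ii)] Some nonzero multilinear polynomial $g$ with degrees in $[d,\infty)$ satisfies
\[
\|Lg\|_p\le C_pd^{1-\eta}\|g\|_p .
\]
Consequently $\|P_tg\|_p\ge\frac12\|g\|_p$ for $t\le d^{\eta-1}/(2C_p)$.
\end{itemize}
\end{thm}

The proof constructs a polynomial $B$ that is very close in $L^p$ both to a polynomial of lower degree and to a polynomial of higher rank. Composing $B$ with itself turns these constant gains into powers of $d$.

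\begin{proof}
Let $b=2/p-1\in(0,1]$ and $\kappa=4C_0$, with $C_0$ as in (\ref{vbe}) and (\ref{ros}). Let $K$ be a sufficiently large absolute constant. In this proof $C$ denotes absolute constants that do not depend on $K$. Set
\[
\eps=e^{-K/b},\quad r=\frac2{1-\eps},\quad\nu=\lceil e^{\eps^{-2}}\rceil,\quad M=\lceil\eps^{-5}\rceil,\quad N=\lceil e^{2M}\rceil,
\]
and also $\theta=1/\nu$ and $\omega=e^{-\eps^{-3}}$. Let $\KK$ be the class of laws of real random variables $\xi$ with
\[
\EE\xi=0,\qquad\EE\xi^2=1,\qquad\|\xi\|_r\le\kappa .
\]
It contains $N(0,1)$ and the uniform law on $\{-1,1\}$. By H\"older's inequality, every law in $\KK$ satisfies
\begin{equation}\label{low}
\|\xi\|_p\ge\|\xi\|_1\ge\kappa^{-r/(r-2)}=\kappa^{-1/\eps}.
\end{equation}
In Steps 1 to 3, the variables of all polynomials are independent and have a common law in $\KK$.

\medskip
\noindent{\it Step 1: A holomorphic family.} For $z=\alpha+i\beta$ define the multilinear polynomials
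\[
V(z)=\sum_{j=1}^Nx_{j0}\prod_{l=1}^{M\nu}\Big(1+\frac{z\,x_{jl}}{\sqrt\nu}\Big)=\sum_kz^kV_k,\qquad U(z)=e^{M(z^2/2-2z)}V(z).
\]
Here $V_k$ is homogeneous of degree $k+1$. For $1\le s\le r$ and all $w\in\C$,
\[
|1+w|^s\le1+s\re w+\frac s2\big((s-1)(\re w)^2+(\operatorname{Im}w)^2\big)+C|w|^r .
\]
This is Taylor's formula for $|w|\le1/2$, and it is clear for $|w|\ge1/2$. Moreover $\nu^{1-r/2}\le e^{-1/\eps}$. Therefore, for $|z|\le10^6$,
\begin{equation}\label{prod}
\Big\|\prod_{l=1}^{M\nu}\Big(1+\frac{z\,x_{jl}}{\sqrt\nu}\Big)\Big\|_s\le\exp\Big(\frac M2\big((s-1)\alpha^2+\beta^2\big)+\frac{M\eps^2}4\Big).
\end{equation}
It follows that the $N$ independent centered summands $Y_j$ of $U(z)$ satisfy
\begin{equation}\label{summ}
\Big(\sum_j\|Y_j\|_s^s\Big)^{1/s}\le2\kappa\exp\Big(\frac{Ms}2\Big(\alpha-\frac2s\Big)^2+\frac{M\eps^2}4\Big).
\end{equation}
If $1\le\alpha\le1+b$, we use (\ref{vbe}) with exponent $s=2/\alpha\in[p,2]$. If $1-2\eps\le\alpha\le1$, we use it with $s=2$. In both cases,
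\begin{equation}\label{strip}
\|U(z)\|_p\le Ce^{5M\eps^2},\qquad1-2\eps\le\alpha\le1+b,\quad|z|\le10^6 .
\end{equation}
This is the only place where $p<2$ is essential: the bound holds in a strip whose width $b+2\eps$ is much larger than $\eps$.

\medskip
\noindent{\it Step 2: Localization of the degrees.} Let $0\le\alpha\le2$ and $10\le\beta\le10^5$, and put $\lambda=M|z|^2\ge100M$. Let $\widetilde U(z)$ be the part of $U(z)$ that corresponds to $\lambda/8\le k<8\lambda$. We claim that
\begin{equation}\label{loc}
\|U(z)-\widetilde U(z)\|_r+[\widetilde U(z)]_\theta\le Ce^{-M}.
\end{equation}
By (\ref{prod}), $\|V(\zeta)\|_r\le Ce^{3M+M|\zeta|^2}$ for $|\zeta|\le10^6$. We apply Cauchy's estimates on the circle $|\zeta|=|z|/e$ for small $k$, and on the circle $|\zeta|=e|z|$ for large $k$. This gives
\[
\sum_{k<\lambda/8}\|z^kV_k\|_r\le Ce^{3M+\lambda/8+\lambda/e^2},\qquad\sum_{k\ge8\lambda}\|z^kV_k\|_r\le Ce^{3M-8\lambda+e^2\lambda}.
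\]
Since $|e^{M(z^2/2-2z)}|=e^{M(\alpha^2-2\alpha)-\lambda/2}\le e^{-\lambda/2}$, the first term in (\ref{loc}) is at most $Ce^{3M-\lambda/5}$. The second term is at most
\[
N\sum_{k\ge\lambda/8}\binom{M\nu}k\Big(\frac{\theta|z|}{\sqrt\nu}\Big)^k\le N\sum_{k\ge\lambda/8}\Big(\frac{eM|z|}{k\sqrt\nu}\Big)^k\le N\sum_{k\ge\lambda/8}e^{-k}\le Ce^{2M-\lambda/8}.
\]
This proves (\ref{loc}). For $\beta=10$, $10^3$ and $10^5$, the polynomial $\widetilde U(z)$ has degrees, respectively, in
\[
I_-=[10M,10^3M],\qquad I_0=[10^5M,10^7M],\qquad I_+=[10^9M,10^{11}M].
\]

\medskip
\noindent{\it Step 3: The building block.} Let $z_0=1-\eps+10^3i$. Let $B$ be the real or the imaginary part of $\widetilde U(z_0)$, whichever has the larger $L^2$ norm, divided by that norm. Norms in $L^2$ depend only on the coefficients, so $B$ does not depend on the law of the variables. It has degrees in $I_0$. We claim that, for every law in $\KK$:
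\begin{itemize}
\item[(a)] The law of $B$ belongs to $\KK$, and $[B]_\theta\le\omega$.
\item[(b)] There are real multilinear polynomials $A_\pm$ with degrees in $I_\pm$ such that
\[
\|B-A_\pm\|_p+[A_\pm]_\theta\le\omega .
\]
\end{itemize}

By orthogonality,
\[
\|U(z_0)\|_2^2=N\big|e^{M(z_0^2/2-2z_0)}\big|^2\Big(1+\frac{|z_0|^2}\nu\Big)^{M\nu}\ge e^{3M\eps^2/2}.
\]
Since $\re z_0=2/r$, inequalities (\ref{ros}) and (\ref{summ}) give
\[
\|U(z_0)\|_r\le C_0\|U(z_0)\|_2+Ce^{M\eps^2/4}.
\]
Recall that $M\eps^2\ge\eps^{-3}$ is large. Using (\ref{loc}), we get $\|\widetilde U(z_0)\|_r\le2C_0\|U(z_0)\|_2$, and the norm by which we divided is at least $\frac12\|U(z_0)\|_2\ge\frac12$. Hence $\|B\|_r\le4C_0=\kappa$ and $[B]_\theta\le Ce^{-M}\le\omega$. This proves (a).

To prove (b), fix a sign and consider the seminorm
\[
\mathcal N(Q)=\inf\big\{\|Q-A\|_p+[A]_\theta\big\}.
\]
The infimum runs over complex multilinear polynomials $A$ in the variables of $V$ with degrees in $I_\pm$. Since $U$ is holomorphic, $\log\mathcal N(U(z))$ is subharmonic. Put $(\beta_1,\beta_2)=(10,10^3+1)$ for the minus sign and $(\beta_1,\beta_2)=(10^5,10^3-1)$ for the plus sign. Consider the rectangle where $1-2\eps\le\alpha\le1+b$ and $\beta$ lies between $\beta_1$ and $\beta_2$. With $b'=b+2\eps$, the function
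\[
h(z)=\sin\Big(\frac{\pi(\alpha-1+2\eps)}{b'}\Big)\,\frac{\sinh(\pi|\beta-\beta_2|/b')}{\sinh(\pi|\beta_1-\beta_2|/b')}
\]
is harmonic in this rectangle. It is at most one on the side $\beta=\beta_1$ and vanishes on the other three sides. Also,
\[
h(z_0)\ge\eps\,e^{-4\cdot10^5/b}\ge10\eps^2 .
\]
By (\ref{loc}), $\mathcal N(U(z))\le Ce^{-M}$ on the side $\beta=\beta_1$. By (\ref{strip}), $\mathcal N(U(z))\le Ce^{5M\eps^2}$ on the whole rectangle. The maximum principle yields
\[
\mathcal N(U(z_0))\le C\exp\big(5M\eps^2-Mh(z_0)\big)\le Ce^{-5M\eps^2}.
\]
By (\ref{loc}), the same bound holds for $\widetilde U(z_0)$. Taking the real or imaginary part and normalizing, we obtain (b).

\medskip
\noindent{\it Step 4: Iteration.} Fix $J\ge0$. Take a rooted tree of depth $J$ in which each internal vertex has one child for each variable of $V$. Place independent standard Gaussian variables, or independent signs, at the leaves. Define the value of an internal vertex to be $B$ evaluated at the values of its children. By (a), the values at each depth are independent and have a common law in $\KK$. The value $B_J$ of the root is a multilinear polynomial in the leaves, with degrees in $[(10^5M)^J,(10^7M)^J]$.

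We claim that there are multilinear polynomials $Q^\pm$ in the leaves such that
\begin{equation}\label{iter}
\|B_J-Q^\pm\|_p\le\tfrac1{10}\kappa^{-1/\eps},
\end{equation}
where $Q^-$ has degree at most $(10^4M)^J$ and $Q^+$ has degrees in $[(10^8M)^J,\infty)$.

Fix a sign. We construct multilinear polynomials $Q_j$ in the values at depth $j$, with $[Q_j]_\theta\le1$ and degrees in $[j+1,\infty)$. Let $Q_0$ be the value of the root. Suppose $Q_j$ is given, with $j<J$. Let $A=A_\pm$ be provided by (b) for the law of the values at depth $j+1$, and let $E=B-A$. The value of a vertex $i$ at depth $j$ is $A_i+E_i$, where $A_i$ and $E_i$ denote $A$ and $E$ evaluated at its children. Define
\[
Q_{j+1}=\sum_S\widehat Q_j(S)\sum_{\substack{T\subset S\\ |T|\le10^{-4}|S|}}\ \prod_{i\in T}E_i\prod_{i\in S\setminus T}A_i .
\]
Since $[A]_\theta+[E]_\theta\le3\omega\le\theta$, we have $[Q_{j+1}]_\theta\le[Q_j]_\theta\le1$.

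Next we follow the degrees. A monomial of $Q_j$ of degree $m$ produces monomials of degree at least $10Mm$. For the minus sign, their degree is at most
\[
10^3Mm+10^{-4}m\cdot10^7M\le10^4Mm .
\]
For the plus sign, it is at least $(1-10^{-4})10^9Mm\ge10^8Mm$.

It remains to bound the terms that we have dropped. For each $S$ there are at most $2^{|S|}$ of them. Their factors are independent, with $\|A_i\|_p\le2$ and $\|E_i\|_p\le\omega$. Thus
\[
\|Q_j-Q_{j+1}\|_p\le\sum_S|\widehat Q_j(S)|\big(4\omega^{10^{-4}}\big)^{|S|}\le\big(4\nu\,\omega^{10^{-4}}\big)^{j+1}.
\]
By the choice of $\nu$ and $\omega$, the sum of these bounds over $j\ge0$ is at most $\frac1{10}\kappa^{-1/\eps}$. So $Q^\pm=Q_J$ satisfies the claim.

\medskip
\noindent{\it Step 5: Conclusion.} Put $\eta_0=\log10/\log(10^8M)$. Since $\log M\le CK/b$, we have $\eta_0\ge c(2-p)$ for an absolute constant $c>0$. Write $v=\|B_J\|_p$. By (\ref{low}) and (\ref{iter}), $v\ge\kappa^{-1/\eps}$ and $\|B_J-Q^\pm\|_p\le v/10$.

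For (i), let $J$ be the largest integer with $(10^4M)^J\le d$. Take $f=Q^-$ and $t=(10^5M)^{-J}\log(10\kappa^{1/\eps})$. Then $1/t\ge c_pd^{1+\eta_0}$ and $\|P_tB_J\|_p\le\|P_tB_J\|_2\le v/10$. Hence
\[
\|f-P_tf\|_p\ge\tfrac7{10}v\ge\tfrac12\|f\|_p>0 .
\]
The assertions follow from $\|f-P_tf\|_p\le t\|Lf\|_p$ and from (\ref{MP}).

For (ii), let $J\ge0$ be the smallest integer with $(10^8M)^J\ge d$. Take $t=\frac1{10}\kappa^{-1/\eps}(10^7M)^{-J}$, so that $1/t\le C_pd^{1-\eta_0}$, and define
\[
g=\frac1t\int_0^tP_sQ^+\,ds .
\]
This polynomial has degrees in $[d,\infty)$. For $s\le t$ we have $\|P_sB_J-B_J\|_2\le v/10$, and therefore $\|g\|_p\ge\frac8{10}v$. Finally,
\[
\|Lg\|_p=\frac1t\|P_tQ^+-Q^+\|_p\le\frac{22v}{10t}\le\frac3t\|g\|_p .
\]
The last assertion of the theorem follows from $\|g-P_sg\|_p\le s\|Lg\|_p$.
\end{proof}

%============================================
\section{Applications}
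%============================================

\subsection{Application to the shift operator}

The $L^p$ bound for the shift operator in \cite{nz} does not improve with the Hermite rank. In $L^2$ the norm of $T_1$ on functions of rank at least $d$ is $d^{-1/2}$. We can now say when this gain persists. Let $\tau_p(d)$ be the supremum of $\|T_1f\|_p/\|f\|_p$ over all dimensions and all nonzero polynomials $f$ of rank at least $d$.

\begin{cor}
If $2\le p<\infty$, then $\tau_p(d)\le\sqrt{\pi p/d}$. If $1<p<2$, then $\tau_p(d)\ge c_pd^{-(1-\eta)/2}$, with $\eta$ as in Theorem \ref{main3}.
\end{cor}

\begin{proof}
Mehler's formula gives $|DP_sh|^2\le P_s(h^2)/(2s)$. For $p\ge2$, Theorem \ref{main2} then yields
\[
\|T_1f\|_p\le\int_0^\infty\|DP_{t/2}P_{t/2}f\|_p\,dt\le\|f\|_p\int_0^\infty t^{-1/2}e^{-dt/p}dt=\sqrt{\frac{\pi p}d}\,\|f\|_p .
\]
For $1<p<2$, Meyer's inequalities (see \cite{nualart}) give $\|(-L)^{-1/2}f\|_p\le C_p\|T_1f\|_p$. Applying this twice, we get $\|g\|_p\le C_p^2\tau_p(d)^2\|Lg\|_p$ for $g$ of rank at least $d$. Now use Theorem \ref{main3} (ii).
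\end{proof}

\subsection{Application to polynomial approximation}

Let $\mathcal E_{q,d}(g)$ be the distance in $L^q(\gamma)$ from $g$ to the polynomials of degree less than $d$. The next result is a dimension-free Jackson theorem.

\begin{cor}
If $1<q\le2$, every polynomial $g$ satisfies
\[
\mathcal E_{q,d}(g)\le\frac q{2(q-1)d}\,\|Lg\|_q .
\]
If $q>2$, no dimension-free bound $\mathcal E_{q,d}(g)\le C_qd^{-1}\|Lg\|_q$ holds.
\end{cor}

\begin{proof}
Let $p=q/(q-1)$. By the Hahn--Banach theorem, $\mathcal E_{q,d}(g)$ is the supremum of $\EE(gf)=\EE(Lg\,L^{-1}f)$ over all $f$ of rank at least $d$ with $\|f\|_p\le1$. If $q\le2$, Theorem \ref{main2} gives $\|L^{-1}f\|_p\le p/(2d)$, and the first assertion follows. Suppose the stated bound holds for some $q>2$. For a polynomial $f$ of rank at least $d$ and a centered polynomial $h$, we then have
\[
|\EE(fh)|=|\EE(Lf\,L^{-1}h)|\le\|Lf\|_p\,\mathcal E_{q,d}(L^{-1}h)\le C_qd^{-1}\|Lf\|_p\|h\|_q .
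\]
Hence $\|f\|_p\le2C_qd^{-1}\|Lf\|_p$, which contradicts Theorem \ref{main3} (ii).
\end{proof}

\subsection{Application to vector-valued functions on the cube}

\begin{cor}
Let $1<s<2$. For functions on the cube with values in the uniformly convex space $\ell_s$, the inequality (\ref{HS}) fails for every $1\le p<\infty$.
\end{cor}

\begin{proof}
Take $g$ from Theorem \ref{main3} (ii), with exponent $s$. Let $G(x)$ be the function $y\mapsto g(x_1y_1,\dots,x_ny_n)$, viewed in $L^s(\{-1,1\}^n)$, which embeds isometrically in $\ell_s$. Then $G$ has degrees in $[d,\infty)$. For every $x$, the norms of $G(x)$ and $LG(x)$ are $\|g\|_s$ and $\|Lg\|_s$. The ratio $\|LG\|/\|G\|$ is therefore $o(d)$ in every $L^p(\ell_s)$.
\end{proof}

%============================================
\section{Appendix}
%============================================

The first lemma controls the singularities on the zero set of a holomorphic function.

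\begin{lemma}\label{integ}
Let $b>0$ and let $F\not\equiv0$ be holomorphic in a ball of $\C^n$. Then $|F|^{b-2}|\partial F|^2$ is locally integrable. If $F$ is a polynomial, this function is integrable against every nonnegative Schwartz function.
\end{lemma}

\begin{proof}
The Laplacian of $(|F|^2+\eps)^{b/2}$ equals $b\,(|F|^2+\eps)^{b/2-2}(b|F|^2+2\eps)|\partial F|^2$, which is nonnegative. Let $\chi\ge0$ be smooth and compactly supported, or a Schwartz function in the polynomial case. Integration by parts and Fatou's lemma give
\[
b^2\int\chi\,|F|^{b-2}|\partial F|^2\le\int|F|^b|\Delta\chi|<\infty . \qedhere
\]
\end{proof}

The next lemma refines (\ref{hor1}).

\begin{lemma}\label{second}
In the setting of Proposition \ref{horm}, every $h$ that is smooth on $\overline\Omega$ satisfies
\[
\|h-\Pi h\|^2\le\frac1c\sum_j\|\db_jh\|^2-\frac1{2c}\sum_j\|(1-\Pi)\db_jh\|^2 .
\]
\end{lemma}

\begin{proof}
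Write $v=h-\Pi h=\db^*\beta$ with $\db\beta=0$, and let $\Pi$ act on forms componentwise. By (\ref{mkh}), and by (\ref{hor1}) applied to each $\beta_j$,
\[
\|v\|^2\ge c\|\beta\|^2+c\|(1-\Pi)\beta\|^2=c\|\Pi\beta\|^2+2c\|(1-\Pi)\beta\|^2 .
\]
On the other hand, $\|v\|^2=\langle\db h,\beta\rangle$. The Cauchy--Schwarz inequality gives
\[
\|v\|^2\le\Big(\frac1c\|\Pi\db h\|^2+\frac1{2c}\|(1-\Pi)\db h\|^2\Big)^{1/2}\|v\|,
\]
which is the assertion.
\end{proof}

The last lemma provides the perturbation used in the proof of Proposition \ref{decay}.

\begin{lemma}\label{direction}
Let $1<q\le2$ and $\sigma>0$. Let $F\not\equiv0$ be holomorphic in $B_R$, and assume that the measure $d\nu=|F|^qd\mu_\sigma$ is finite on $B_R$. Then there is a holomorphic function $G$ in $B_R$ such that
\[
\int_{B_R}\Big|\frac GF-\dot\varphi_\sigma\Big|^2d\nu\le\int_{B_R}\ddot\varphi_\sigma\,d\nu+2nc_\sigma^2\,\nu(B_R\setminus B_{R/2})+\frac{32c_\sigma}{R^2}\,\nu(B_R).
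\]
\end{lemma}

\begin{proof}
Write $\varphi=\varphi_\sigma$, $c=c_\sigma$ and $a=q/2$. For $0<\eps<1/4$, we work on $\Omega=B_{(1-\eps)R}$ with the weight
\[
\psi=\varphi+(1-a)\log(|F|^2+\eps).
\]
It is smooth on $\overline\Omega$. Because $a\le1$, its complex Hessian is at least $cI$. As $\eps\downarrow0$, the function $|F|^2e^{-\psi}$ increases to the density of $\nu$.

Let $h=\dot\varphi F$, $G_\eps=\Pi h$ and $v_j=(1-\Pi)(\bar z_jF)$. By (\ref{phi}), $(1-\Pi)\db_jh=2c^2v_j$. Lemma \ref{second} and the last identity in (\ref{phi}) give
\begin{equation}\label{app1}
\|h-G_\eps\|^2\le\int_{B_R}(\ddot\varphi+2nc^2)\,d\nu-2c^3\sum_j\|v_j\|^2 .
\end{equation}

We bound $\|v_j\|$ from below by duality. Let $0\le\chi\le1$ be smooth, equal to one on $B_{R/2}$ and supported in $B_{3R/4}$, with $|\nabla\chi|\le8/R$. Put $k_j=-e^\psi\partial_j(e^{-\psi}\chi F)$. Since $\db_jv_j=F$, integration by parts gives
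\[
\langle v_j,k_j\rangle=\int\chi|F|^2e^{-\psi},\qquad
\|k_j\|^2=\int\big(|\db_j\chi|^2+\chi^2\,\partial_j\db_j\psi\big)|F|^2e^{-\psi}.
\]
Moreover,
\[
0\le(\partial_j\db_j\psi-c)|F|^2e^{-\psi}=(1-a)\frac{\eps|F|^2|\partial_jF|^2}{(|F|^2+\eps)^{3-a}}\,e^{-\varphi}\le\eps^{a/2}|F|^{a-2}|\partial F|^2e^{-\varphi}.
\]
By Lemma \ref{integ}, the integral of the right-hand side against $\chi^2$ tends to zero with $\eps$. We now use $\|v_j\|^2\ge\frac2c\langle v_j,k_j\rangle-\frac1{c^2}\|k_j\|^2$ and $\sum_j|\db_j\chi|^2\le16/R^2$ to obtain
\[
\liminf_{\eps\to0}\sum_j\|v_j\|^2\ge\frac nc\int(2\chi-\chi^2)\,d\nu-\frac{16}{c^2R^2}\,\nu(B_R)\ge\frac nc\,\nu(B_{R/2})-\frac{16}{c^2R^2}\,\nu(B_R).
\]
Substituting in (\ref{app1}), we see that $\limsup_{\eps\to0}\|h-G_\eps\|^2$ is at most the right-hand side of the inequality in the statement.

Since $e^{-\psi}\ge(|F|^2+1)^{a-1}e^{-\varphi}$, the holomorphic functions $G_\eps$ are bounded in $L^2$ on each compact subset of $B_R$ for small $\eps$. Along a subsequence they converge locally uniformly to a holomorphic function $G$. Fatou's lemma gives
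\[
\int_{B_R}|G-\dot\varphi F|^2|F|^{q-2}d\mu_\sigma\le\limsup_{\eps\to0}\|h-G_\eps\|^2,
\]
and the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{vbe} B. von Bahr and C.-G. Esseen, Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$. {\it Ann. Math. Statist.} {\bf 36} (1965).

\bibitem{ber} B. Berndtsson, Curvature of vector bundles associated to holomorphic fibrations. {\it Ann. of Math.} {\bf 169} (2009).

\bibitem{bl} B. Berndtsson and L. Lempert, A proof of the Ohsawa--Takegoshi theorem with sharp estimates. {\it J. Math. Soc. Japan} {\bf 68} (2016).

\bibitem{bp} B. Berndtsson and M. P\u{a}un, Bergman kernels and the pseudoeffectivity of relative canonical bundles. {\it Duke Math. J.} {\bf 145} (2008).

\bibitem{cs} S.-C. Chen and M.-C. Shaw, {\it Partial Differential Equations in Several Complex Variables}. AMS and International Press, 2001.

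\bibitem{cfm} D. Cordero-Erausquin, M. Fradelizi and B. Maurey, The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems. {\it J. Funct. Anal.} {\bf 214} (2004).

\bibitem{dh} B. K. Driver and B. C. Hall, Yang--Mills theory and the Segal--Bargmann transform. {\it Comm. Math. Phys.} {\bf 201} (1999).

\bibitem{ei1} A. Eskenazis and P. Ivanisvili, Dimension independent Bernstein--Markov inequalities in Gauss space. {\it J. Approx. Theory} {\bf 253} (2020).

\bibitem{ei2} A. Eskenazis and P. Ivanisvili, Polynomial inequalities on the Hamming cube. {\it Probab. Theory Related Fields} {\bf 178} (2020).

\bibitem{ei3} A. Eskenazis and P. Ivanisvili, Sharp growth of the Ornstein--Uhlenbeck operator on Gaussian tail spaces. {\it Israel J. Math.} {\bf 253} (2023).

\bibitem{freud} G. Freud, On an inequality of Markov type. {\it Dokl. Akad. Nauk SSSR} {\bf 197} (1971).

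\bibitem{hmo} S. Heilman, E. Mossel and K. Oleszkiewicz, Strong contraction and influences in tail spaces. {\it Trans. Amer. Math. Soc.} {\bf 369} (2017).

\bibitem{hor} L. H\"ormander, $L^2$ estimates and existence theorems for the $\db$ operator. {\it Acta Math.} {\bf 113} (1965).

\bibitem{in} P. Ivanisvili and F. Nazarov, On Weissler's conjecture on the Hamming cube I. {\it Int. Math. Res. Not.} (2022).

\bibitem{janson} S. Janson, On complex hypercontractivity. {\it J. Funct. Anal.} {\bf 151} (1997).

\bibitem{kk} Z. Kabluchko and A. Klimovsky, Complex random energy model: zeros and fluctuations. {\it Probab. Theory Related Fields} {\bf 158} (2014).

\bibitem{kosov} E. Kosov, Dimension-free Markov--Bernstein inequalities for product measures. Preprint, 2026.

\bibitem{mn} M. Mendel and A. Naor, Nonlinear spectral calculus and super-expanders. {\it Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 119} (2014).

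\bibitem{nualart} D. Nualart, {\it The Malliavin Calculus and Related Topics}, second edition. Springer, 2006.

\bibitem{nz} D. Nualart and H. Zhou, Total variation estimates in the Breuer--Major theorem. arXiv:1807.09707, 2018.

\bibitem{pisier} G. Pisier, Probabilistic methods in the geometry of Banach spaces. In {\it Probability and Analysis}, Lecture Notes in Math. {\bf 1206}, Springer, 1986.

\bibitem{ros} H. P. Rosenthal, On the subspaces of $L^p$ $(p>2)$ spanned by sequences of independent random variables. {\it Israel J. Math.} {\bf 8} (1970).

\bibitem{sher} A. A. Sherstov, Making polynomials robust to noise. {\it Theory Comput.} {\bf 9} (2013).

\end{thebibliography}

\end{document}
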